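\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\TT}{\mathbb T}
\newcommand{\sK}{\mathsf K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bp}{\bar\pi}
\newcommand{\Lf}{L_{\mathrm{fin}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
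\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Optimal non-vanishing at cubic level]{The Optimal Proportion of Non-vanishing for Almost All Cubic Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the newforms of weight $2k\le 2K$ and level $N^3$, where $N$ runs over all square-free integers up to $X$. If $K/\log X\to\infty$, we prove that almost all of those with root number $+1$ have non-zero central $L$-value. This gives the optimal proportion $1/2$ where mollification gives $1/4$. The main tool is an inequality, with an absolute constant, between the proportions of vanishing at the levels $N^3$ and $(Np)^3$.
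\end{abstract}
\maketitle

\section{Introduction}

Modular symbols express the central $L$-values of all newforms of a given weight and level through one linear form, integration from $0$ to $i\infty$. This form extends to completed cohomology \cite{Em}, where it is tied to the interpolation of Kato's zeta elements (\cite{CW}, \cite{Na}). We use it to compare the numbers of vanishing central values at different levels, and apply the comparison to newforms of cubic level.

We keep the notation of Pi, Wang and Zhang \cite{PWZ}. For $k\ge2$ and square-free $N$, the set $\cA(2k,N^3)$ consists of the cuspidal representations $\pi$ of $PGL_2(\mathbb A_\Q)$ of weight $2k$ and level $N^3$, and $\epsilon(\pi)$ is the root number. A sum marked $\flat$ is over square-free integers.

\begin{thm}\label{thm-main}
Let $X\to\infty$ and $K/\log X\to\infty$. Then
\[
\sideset{}{^\flat}\sum_{N\le X}\ \sum_{2\le k\le K}\ \sum_{\substack{\pi\in\cA(2k,N^3)\\ \Lf(1/2,\pi)\ne0}}1
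=\Big(\frac12+o(1)\Big)\sideset{}{^\flat}\sum_{N\le X}\ \sum_{2\le k\le K}\#\cA(2k,N^3).
\]
Moreover, for all but $o(XK)$ of the pairs $(N,k)$, a proportion $1-o(1)$ of the $\pi\in\cA(2k,N^3)$ with $\epsilon(\pi)=1$ have $\Lf(1/2,\pi)\neq0$.
\end{thm}

\begin{thm}\label{thm-harmonic}
Suppose in addition that $K\le X$. For all but $o(XK)$ of the pairs $(N,k)$ we have
\[
\sum_{\substack{\pi\in\cA(2k,N^3)\\ \Lf(1/2,\pi)\ne0}}\frac1{\Lf(1,\pi,\mathrm{sym}^2)}
=\Big(\frac12+o(1)\Big)\sum_{\pi\in\cA(2k,N^3)}\frac1{\Lf(1,\pi,\mathrm{sym}^2)}.
\]
\end{thm}

The constant $1/2$ is best possible, because half of the root numbers are $-1$. The lower bound $1/4-\epsilon$ for the harmonic proportion is \cite[Theorem 1.2]{PWZ}. The same constant had been obtained by Iwaniec and Sarnak \cite{IS} for square-free level and by Balkanova and Frolenkov \cite{BF} for prime power level. Even under the Generalized Riemann Hypothesis, low-lying zeros give proportions short of $1/2$, for a single level \cite{ILS} and on average over the level \cite{CLM}. At level one, Xue \cite{Xue} has recently studied the problem through the Shimura lift modulo $2$, and Jin \cite{Jin} has proved that no eigenform with root number $+1$ has vanishing central value. Our argument starts from this last result.

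\begin{remark}
One expects the proportion $1/2$ for every fixed $k$ and all $N\to\infty$. We do not prove this, and for fixed $k$ our theorems do not improve on \cite{PWZ}. They allow the level to be almost exponentially large in the weight. The factor $\log X$ comes from the size of a determinant (Lemma \ref{lem-height}). The terms $o(1)$ are ineffective. We obtain no lower bound for the non-zero values, so the implication for Landau--Siegel zeros in \cite{IS} does not apply.
\end{remark}

We now describe the comparison of levels. Let $Z(k,N)$ be the number of $\pi\in\cA(2k,N^3)$ with $\epsilon(\pi)=1$ and $\Lf(1/2,\pi)=0$. Put
\[
\psi(N)=N^3\prod_{q\mid N}(1+q^{-1}),\qquad
\delta(N,K)=\frac1{\psi(N)K^2}\sum_{2\le k\le K}Z(k,N).
\]
The dimension formula gives $\delta(N,K)\ll1$.

\begin{thm}\label{thm-transfer}
There are an absolute constant $C\ge2$ and numbers $\cE(N,p,W)\ge0$, defined for square-free $N$, primes $p\nmid N$ and $W\ge2$, with the following properties. We have
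\begin{equation}\label{eq-budget}
\sum_{p\nmid N}\cE(N,p,W)\log p\ll W\log(NW),
\end{equation}
and for $W\ge10p$ and $K\ge2$ we have
\begin{equation}\label{eq-transfer}
\delta(Np,K)\le C\Big(\delta(N,W)+\frac1p+\frac{\cE(N,p,W)}K\Big).
\end{equation}
\end{thm}

The essential point is that $C$ depends on neither $p$ nor $W$. This lets us insert the prime factors of a typical $N$ one at a time, although their number is unbounded. Such an induction on the ramified primes is familiar from the work of Khare and Wintenberger \cite{KW}. The local input is Pa\v sk\=unas's description of the blocks of $GL_2(\Q_p)$ \cite{Pa2}, which we use in the manner of \cite{Pa3}. Proposition \ref{prop-torus} is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}. The use of Iwasawa modules to bound multiplicities in the weight aspect, in Section \ref{sec-small}, follows Marshall \cite{Ma}.

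Section \ref{sec-prelim} sets up the representation theory and the modular symbols. Section \ref{sec-local} contains the local results, from which Theorem \ref{thm-transfer} is deduced in Section \ref{sec-transfer}. Inequality \eqref{eq-transfer} says nothing when $p$ is small, and Section \ref{sec-small} treats such primes by an ineffective argument. Theorems \ref{thm-main} and \ref{thm-harmonic} are proved in Section \ref{sec-final}. Appendix \ref{app} gives a short proof of the level one result.

\section{Notation and Preliminaries}\label{sec-prelim}

Fix a prime $p$. Let $\F$ be a sufficiently large finite field of characteristic $p$, let $\cO$ be its ring of Witt vectors, and let $E=\cO[1/p]$. We write $\ell(\cdot)$ for the length of an $\cO$-module, $A^\vee=\Hom_\cO(A,E/\cO)$ for the dual, and $A[\fa]$ for the part of $A$ killed by $\fa$. In Sections \ref{sec-prelim}--\ref{sec-transfer} all implied constants are absolute.

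\subsection{Local groups}
Let $G=PGL_2(\Q_p)$ and $\sK=PGL_2(\Z_p)$. Let $\sK_1$ be the principal congruence subgroup of level $p$, and let $\sK_0(p^a)$ be the subgroup whose lower left entries are divisible by $p^a$. Let $I=\sK_0(p)$, with maximal pro-$p$ subgroup $I_1$. Put
\[
t=\sm p001,\quad s=\sm{-1}001,\quad w=\sm0110,\quad T_0=\sm{\Z_p^\times}001,
\]
\[
D_i=\sm1{p^i}01-1,\qquad \bar D_i=\sm10{p^i}1-1\qquad\text{in }\Z[G].
\]
Let $L_n=\Sym^{2n}\cO^2\otimes\det^{-n}$ and $V_n=L_n[1/p]$. The vector $v_n=(e_1e_2)^n$ is fixed by the diagonal torus, and $wv_n=(-1)^nv_n$.

\begin{lemma}\label{lem-degree}
Let $v$ be a vector in a smooth representation of $G$, and let $u=(t-1)v$. If $D_i^au=\bar D_j^au=0$ with $a\ge1$, then $D_i^atv=\bar D_{j-1}^atv=0$. In particular, a vector fixed by $t$ is fixed by $SL_2(\Q_p)$.
\end{lemma}

\begin{proof}
The kernel of $D_i^a$ is stable under $t^{-1}$ and contains $t^{-l}v$ for large $l$. Hence it contains $tv=u+t^{-1}u+\dots+t^{-l}u+t^{-l}v$. Likewise, the kernel of $\bar D_{j-1}^a$ is stable under $t$, and it contains $tu$, as well as $t^lv$ for large $l$. Hence it contains $tv=t^{l+1}v-tu-\dots-t^lu$.
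\end{proof}

Suppose that $p\ge5$. For $j$ modulo $p-1$, let $\omega^j$ be the character $\sm abcd\mapsto(a/d)^j\bmod p$ of $I$. If $2j\not\equiv0$, let $\sigma_j=\Sym^r\F^2\otimes\det^j$, where $0<r<p-1$ and $r\equiv-2j$. We recall two standard facts.
\begin{itemize}
\item[(K1)] The representation $\Ind_I^\sK\omega^j$ has length two, with socle $\sigma_j$ and cosocle $\sigma_{-j}$. For $0\le r\le p-3$ with $r\equiv-2j$, there are non-split extensions of $PGL_2(\F_p)$-modules, in both directions, between $\Sym^r\otimes\det^j$ and $\Sym^{p-3-r}\otimes\det^{1-j}$. The radical of $\F[PGL_2(\F_p)]$ has cube zero.
\item[(K2)] The powers of $e_1^pe_2-e_1e_2^p$ filter $L_n/p$, with graded pieces indexed by $0\le i\le 2n/(p+1)$. The last piece is the irreducible module $\Sym^{2n-i(p+1)}\otimes\det^{i-n}$. Every other piece is $\Ind_I^\sK\omega^{i-n}$.
\end{itemize}
We denote by $\mu_\sigma(n)$ the multiplicity of an irreducible module $\sigma$ in $L_n/p$.

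\subsection{Blocks}\label{subsec-blocks}
The category of locally admissible smooth representations of $G$ on torsion $\cO$-modules is a product of blocks. Only finitely many blocks will occur, and we take $\F$ so large that their irreducible objects are absolutely irreducible. The centre $R$ of a block acts on each of its objects. For every $p$, the ring $R$ is complete, local and noetherian, and homomorphisms between injective hulls of irreducible objects form finitely generated $R$-modules (\cite{Pa2}, \cite{PT}). Let $\fm$ be the maximal ideal of $R$.

For $p\ge5$, we call a block \emph{regular} if its irreducible objects are given by one of the following.
\begin{itemize}
\item[(ss)] The supersingular representation $\bp=\cInd_\sK^G\sigma_j/T$, where $2j\not\equiv0$ and $T$ is the Hecke operator. Its $\sK$-socle is $\sigma_j\oplus\sigma_{-j}$.
\item[(ps)] The principal series $\bp$ and $\bp'$ induced from characters $\chi$ and $\chi^{-1}\omega$ of the diagonal torus, where $\chi|_{T_0}=\omega^j$ and $2j\not\equiv0,2$. Their $\sK$-socles are $\sigma_j$ and $\sigma_{1-j}$.
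\end{itemize}
In both cases $\bp^{I_1}=\omega^j\oplus\omega^{-j}$. The constituents of the $\sK$-socle are called the \emph{weights} of $\bp$. By the description of the quotients $\cInd\sigma/(T-\lambda)$ in \cite{BL} and \cite{Br}, only six irreducible $\sK$-modules can map non-trivially to an object of a non-regular block. They are the modules $\Sym^r\otimes\det^j$ with $2j\equiv0$ or $2$.

In a regular block, let $\Omega$ and $\Omega'$ be the injective hulls of $\bp$ and $\bp'$. We use the following results of \cite[\S\S5, 6, 8]{Pa2}.
\begin{itemize}
\item[(B1)] $\Omega$ is injective among all smooth representations of $G$, and hence among those of any open subgroup.
\item[(B2)] $R=\End_G(\Omega)$ is a power series ring in three variables over $\cO$. In case (ps), $\Hom_G(\Omega',\Omega)$ is free of rank one over $R$.
\item[(B3)] $\Omega[\fm]$ is $\bp$ in case (ss), and is a non-split extension of $\bp'$ by $\bp$ in case (ps).
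\end{itemize}
By (B1), the functor $Y(L)=\Hom_\sK(L,\Omega)^\vee$ is exact. For irreducible $\sigma$, the operator $T-\lambda$ is surjective on $\Hom_G(\cInd\sigma,\Omega)$, and the dimension of its kernel is the multiplicity of $\bp$ in $\cInd\sigma/(T-\lambda)$. So $Y(\sigma)=0$ unless $\sigma$ is a weight of $\bp$, in which case $Y(\sigma)$ is a power series ring in one variable over $\F$. It is cyclic over $R$ by (B3). For a weight $\sigma$ we may therefore write
\begin{equation}\label{eq-asigma}
Y(\sigma)\cong R/\fa_\sigma\cong\F[[u]].
\end{equation}

\subsection{Completed modular symbols}\label{subsec-symbols}
Let $p$ be any prime, and let $N$ be square-free and prime to $p$. Let $\Gamma\subset PGL_2(\Q)$ be the image of the group of matrices in $GL_2(\Z[1/p])$ whose lower left entry is divisible by $N^3$. Let $\mathrm{Div}^0$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$. Consider the homomorphisms $\Phi:\mathrm{Div}^0\to C^\infty(G,E/\cO)$ which satisfy
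\[
\Phi(\gamma\fd)(\gamma g)=\Phi(\fd)(g)\qquad(\gamma\in\Gamma)
\]
and are smooth for right translation by $G$.

A finite union of cosets $\Gamma\alpha\subset PGL_2(\Q)$ which is stable under right multiplication by $\Gamma$ defines a $G$-equivariant operator $\Phi\mapsto\sum_\alpha\Phi(\alpha\fd)(\alpha g)$. This gives the Hecke operators $T_h$ for $(h,Np)=1$, and the Fricke involution $\cW$, for which $\alpha=\sm01{N^3}0$. For each prime $q\mid N$ it also gives an idempotent $e_q$, namely $q^{-1}$ times the trace to level $N^3/q$. The idempotents $e_q$ and $\cW e_q\cW$ all commute, because the level is divisible by $q^3$ (see \cite{Ne}). Let $\cS$ be their common kernel. It is a direct summand, the $N$-new part. Put $\widehat\cS=\Hom_\cO(E/\cO,\cS)$ and
\[
z(\Phi)=\Phi(\{\infty\}-\{0\})(1).
\]
Since $t\in\Gamma$ fixes $0$ and $\infty$, we have $z\circ t=z$.

Let $a\in\{0,3\}$. Strong approximation gives $G=\Gamma\sK_0(p^a)$. For a finite module $L$, the formula $\Phi_v(\fd)(\gamma\kappa)=\phi(\gamma^{-1}\fd)(\kappa v)$ therefore identifies $\Hom_{\sK_0(p^a)}(L,\cS)$ with the space of $N$-new, $s$-invariant modular symbols $\phi$ on $\Gamma_0(N^3p^a)$ with values in $L^\vee$. The $\psi(N)$ Manin symbols generate $\mathrm{Div}^0$ over $\Gamma_0(N^3)$, so
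\begin{equation}\label{eq-adm}
\ell(\Hom_\sK(L,\cS))\le\psi(N)\ell(L).
\end{equation}
In particular $\cS$ is admissible.

Let $f$ be a newform of weight $2n+2$ and level $N^3p^a$. By the Eichler--Shimura isomorphism and multiplicity one, its eigenspace in $\Hom_{\sK_0(p^a)}(V_n,\widehat\cS[1/p])$ is a line, after extension of scalars. Let $\phi_f$ span this line, and put $u_f=\phi_f(v_n)$. Then
\begin{equation}\label{eq-uf}
z(u_f)=0\iff L(1/2,f)=0,\qquad \sm01{N^3p^a}0\cW u_f=-\epsilon(f)u_f .
\end{equation}
The first assertion holds because $z(u_f)$ is a non-zero multiple of $\int_0^{i\infty}f(\tau)\tau^nd\tau$. For the second, the displayed matrix multiplies $v_n$ by $(-1)^n$, while the Fricke eigenvalue of $f$ is $(-1)^{n+1}\epsilon(f)$.

\subsection{A determinant}
For $m,n\ge1$, let $\cN_n(m)$ be the module of all $\phi\in\Hom_\sK(L_n,\cS[p^m])$ such that
\[
\cW\phi=(-1)^{n+1}\phi,\qquad z(T_h\phi(v_n))=0\quad\text{whenever }(h,Np)=1.
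\]

\begin{lemma}\label{lem-height}
There is a positive integer $\Delta_{N,n}$, independent of $p$, such that $\log\Delta_{N,n}\ll\psi(N)n^2\log(2nN)$ and
\[
\ell(\cN_n(m))\le v_p(\Delta_{N,n})+mZ(n+1,N)+O\big(m\psi(N)(1+n/p)\big).
\]
\end{lemma}

\begin{proof}
A symbol on $\Gamma_0(N^3)$ is determined by its $d=(2n+1)\psi(N)$ coordinates on Manin symbols. Let $B=\lceil(n+1)\psi(N)/6\rceil$. Consider the linear system consisting of Manin's relations, invariance under $s$, the conditions of being $N$-new, the equation $\cW\phi=(-1)^{n+1}\phi$, and the equations $z(T_h\phi(v_n))=0$ for $h\le B$ with $(h,N)=1$. Multiply each equation by a power of $N$ or $h$ to make it integral. Its coefficients are then at most $(2nN)^{O(n)}$. Indeed, by continued fractions it involves $(2nN)^{O(1)}$ integer matrices, with entries at most $(2nN)^{O(1)}$, acting on $\Sym^{2n}$.

Let $\rho$ be the rank of the system, and let $\Delta_{N,n}$ be the absolute value of a non-zero minor of order $\rho$. Hadamard's inequality gives the bound for $\log\Delta_{N,n}$.

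In characteristic zero the cuspidal symbols have codimension at most $\psi(N)$. A cuspidal solution has the form $\sum c_f\phi_f$, where $f$ runs over the newforms with $\epsilon(f)=1$. The $h$-th Fourier coefficient of such an $f$ is zero if $(h,N)>1$. So the first $B$ coefficients of $\sum c_fz(u_f)f$ vanish, and this form is zero by the valence formula. Therefore $d-\rho\le Z(n+1,N)+\psi(N)$.

The solutions modulo $p^m$ form a module of length at most $v_p(\Delta_{N,n})+m(d-\rho)$. Deleting the equations with $p\mid h$ increases this length by at most $mB/p$. The elements of $\cN_n(m)$ satisfy all the remaining equations.
\end{proof}

We define
\begin{equation}\label{eq-defE}
\cE(N,p,W)=\frac1{\psi(N)W^2}\sum_{1\le n\le W-1}v_p(\Delta_{N,n}).
\end{equation}
Lemma \ref{lem-height} gives \eqref{eq-budget}.

\section{Local results for regular blocks}\label{sec-local}

In this section $p\ge5$, and $A$ is an object of a fixed regular block.

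\subsection{The torus functor}
Put $\cK(A)=(A/(t-1)A)^{T_0}$. The element $w$ acts on $\cK(A)$ as an involution. We denote its eigenspaces by $\cK^\eta(A)$, where $\eta=\pm1$.

\begin{prop}\label{prop-torus}
The operator $t-1$ is injective on $A$, and $\cK$ is exact. For each $\eta$, exactly one irreducible object $\bp$ of the block has $\cK^\eta(\bp)\ne0$. If $\Omega$ is its injective hull, there is $\xi\in\cK^\eta(\Omega)^\vee$ such that the map
\[
\Hom_G(A,\Omega)\to\cK^\eta(A)^\vee,\qquad F\mapsto\xi\circ\cK^\eta(F),
\]
is an isomorphism for every $A$.
\end{prop}

\begin{proof}
The block contains no character, so $t-1$ is injective by Lemma \ref{lem-degree}. Hence $A\mapsto A/(t-1)A$ is exact. For the exactness of $\cK$, it suffices that $H^1(T_0,\bp/(t-1)\bp)=0$ for each irreducible $\bp$. We check this and compute $\cK^\eta(\bp)$.

Suppose that $\bp$ is induced from $\chi$. The two fixed points of the torus on $\mathbb P^1$ contribute the characters $\chi^{\pm1}$, which are non-trivial on the torsion subgroup of $T_0$. They do not affect the cohomology. The open orbit contributes $C_c^\infty(\Q_p^\times,\F)$, whose quotient by $t-1$ is $C^\infty(T_0,\F)$. So $H^1$ vanishes, and $\cK(\bp)$ is a line. It is spanned by the function
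\[
\sm abcd\mapsto\chi\Big(\frac{ad-bc}{cd}\Big)\mathbf 1_{|c|=|d|},
\]
on which $w$ acts by $(-1)^j$. The sign for $\bp'$ is the opposite one.

Suppose that $\bp$ is supersingular. By Berger \cite{Be}, the restriction of $\bp^\vee$ to the Borel subgroup is $\varprojlim_\psi D^\sharp(V)$, where $V$ is an absolutely irreducible two-dimensional mod $p$ representation of the Galois group of $\Q_p$. Thus
\[
(\bp/(t-1)\bp)^\vee=D(V)^{\psi=1}=H^1_{\mathrm{Iw}}(\Q_p,V)
\]
by Fontaine's theorem \cite{CC}. Here $\psi$ is the usual operator on $(\varphi,\Gamma)$-modules. This module is free of rank two over $\F[[T_0]]$, since $H^0$ and $H^2$ vanish for every twist of $V$. So $H^1(T_0,\bp/(t-1)\bp)=0$ and $\dim\cK(\bp)=2$.

We claim that both signs occur. If $(t-1)v$ is fixed by $\sK_1T_0$, then $tv$ is fixed by $wIw$, by Lemma \ref{lem-degree} and the injectivity of $t-1$. As $\bp^I=0$, it follows that $\bp^{\sK_1T_0}$ embeds in $\cK(\bp)$. Write the weights of $\bp$ as $\sigma_{\pm n}$ with $1\le n\le(p-3)/2$, so that $\sigma_{-n}=L_n/p$. By (K1) there is a non-split extension $\tau$ of $L_{n-1}/p$ by $\sigma_n$. Since $Y(L_{n-1}/p)=0$, restriction gives $\Hom_\sK(\tau,\Omega)\cong\Hom_\sK(\sigma_n,\Omega)$. Taking $\fm$-torsion, we find that $\tau\subset\bp$. Thus both $L_n/p$ and $L_{n-1}/p$ are subquotients of $\bp^{\sK_1}$. The group generated by $T_0$ and $w$ acts semisimply on $\bp^{\sK_1}$, and the vectors $v_n$ and $v_{n-1}$ have opposite signs. This proves the claim.

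Finally, choose $\xi$ to be non-zero on the line $\cK^\eta(\bp)\subset\cK^\eta(\Omega)$. We obtain a morphism of exact functors which is an isomorphism on irreducible objects. It is therefore an isomorphism.
\end{proof}

\subsection{Multiplicities}
Let $\bp$ be any irreducible object of the block, with parameter $j$ and injective hull $\Omega$.

\begin{prop}\label{prop-mult}
Let $A$ be admissible, and put $\cM=\Hom_G(A,\Omega)$ and $d_\sigma=\dim\Hom_\sK(\sigma,A)$. Then $\cM/\fa_\sigma\cM$ has finite length for each weight $\sigma$ of $\bp$. We have
\begin{equation}\label{eq-mult}
\ell(\cM\otimes_RY(L_n/p))\le\sum_{\sigma}\mu_\sigma(n)d_\sigma,
\end{equation}
where $\sigma$ runs over all irreducible modules, provided that $n\not\equiv-j\pmod{p-1}$ in case {\rm(ps)}. In that case, the ideals \eqref{eq-asigma} attached to $\bp$ and $\bp'$ coincide.
\end{prop}

\begin{proof}
For a finite $\sK$-module $\tau$, consider the natural map
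\begin{equation}\label{eq-eval}
\Hom_G(A,\Omega)\otimes_RY(\tau)\to\Hom_\sK(\tau,A)^\vee.
\end{equation}
Both sides are right exact contravariant functors of $A$. So the map is always bijective if it is bijective for the injective hulls of the irreducible objects. In case (ss) this holds for every $\tau$. Hence $\ell(\cM/\fa_\sigma\cM)=d_\sigma$, and \eqref{eq-mult} follows.

In case (ps), put $\sigma=\sigma_j$ and $\sigma'=\sigma_{1-j}$. Let $\tau$ be the non-split extension with socle $\sigma'$ and cosocle $\sigma$. Then $Y(\tau)=R/\fa_\sigma$ and $\Hom_\sK(\tau,\Omega')^\vee=R/\fa_{\sigma'}$. Moreover $\Hom_\sK(\tau,\bp')=0$, because $\sigma$ is not a constituent of $(\bp')^{\sK_1}=\Ind_I^\sK\omega^{1-j}$.

Let $F$ generate $\Hom_G(\Omega',\Omega)$. Then $\Hom_G(\ker F,\Omega)=0$, so all constituents of $\ker F$ are isomorphic to $\bp'$. Hence $\Hom_\sK(\tau,\ker F)=0$. This says that, for $A=\Omega'$, the map \eqref{eq-eval} is a surjection $R/\fa_\sigma\to R/\fa_{\sigma'}$. Both rings are domains of dimension one, so it is bijective and $\fa_\sigma=\fa_{\sigma'}$. For every admissible $A$ we now have
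\[
\ell(\cM/\fa_\sigma\cM)=\dim\Hom_\sK(\tau,A)\le d_\sigma+d_{\sigma'}.
\]

It remains to see that $\mu_\sigma(n)\le\mu_{\sigma'}(n)$. We use (K2). If $\sigma$ occurs in the piece $i$ as $\sigma_{i-n}$, then $i\ge1$ by our assumption on $n$, and $\sigma'$ is the cosocle of the piece $i-1$. If $\sigma$ occurs as the cosocle $\sigma_{n-i}$ of a piece $i$ other than the last, then $\sigma'$ is the socle of the piece $i+1$.
\end{proof}

\subsection{Annihilators at cubic level}
The map $\sm abcd\mapsto(\beta,\gamma)=(b/a,c/pa)\bmod p$ is a homomorphism from $I_1$ onto $\F_p^2$. Let $H$ be its kernel, so that $T_0H=t\sK_0(p^3)t^{-1}$.

Let $\fa$ be the annihilator of the $\omega^j$-eigenspace of $I$ in $\Omega[p]$. By (B3), the dual $Y(\Ind_I^\sK\omega^j)$ of this eigenspace is cyclic, so it is $R/\fa$. In case (ps) we have $\fa=\fa_\sigma$, and this ideal is the same for $\Omega$ and $\Omega'$. In case (ss), $R/\fa$ is an extension of the two modules $R/\fa_\sigma$. It is then a Cohen--Macaulay ring of dimension one and multiplicity two, so its embedding dimension is at most two. Using unique factorization in $\F[[u,v]]$, we obtain in both cases elements $f_0,f_\sigma\in R$ such that
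\begin{equation}\label{eq-a}
\fa_\sigma=(p,f_0,f_\sigma),\qquad \fa=\Big(p,f_0,\prod_\sigma f_\sigma\Big).
\end{equation}
Here and below, $\sigma$ runs over the weights of $\bp$. The ideal $\fa$ kills the $\sK$-socle of $\Omega$, so (K1) gives
\begin{equation}\label{eq-K1}
\fa^3\,\Omega[p]^{\sK_1}=0.
\end{equation}

\begin{prop}\label{prop-ann}
There are $x,g\in R$ such that $x^{2p}$ and $g$ kill $A[p]^H$ for every $A$, and such that
\[
\ell\big(\cQ/(p^m,x^{2pm},g^m)\cQ\big)\le2p\sum_\sigma\ell(\cQ/\fa_\sigma^{400m}\cQ)
\]
for every finitely generated $R$-module $\cQ$ and every $m\ge1$.
\end{prop}

\begin{proof}
There are $p+1$ groups strictly between $H$ and $I_1$. Two of them are $G$-conjugate to $\sK_1$. The others are the groups $H_\lambda=\{\gamma+\lambda\beta=0\}$ with $\lambda\in\Z_p^\times$, and these form two classes under conjugation by $T_0$.

The elements $s$ and $w_\lambda=\sm01{p\lambda}0$ generate a Klein four-group which normalizes $H_\lambda$. On $I_1/H_\lambda$, the element $s$ acts by inversion and $w_\lambda$ acts trivially. We first show that each character $\theta$ of this four-group occurs at most once in $\Omega[\fm]^{H_\lambda}$.

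In case (ps), the groups $H_\lambda$ and $I_1$ have the same two orbits on $\mathbb P^1$. So $\bp^{H_\lambda}=\omega^j\oplus\omega^{-j}$, where $s$ acts by $(-1)^j$ and $w_\lambda$ exchanges the summands. For $\bp'$ the sign of $s$ is the opposite one, which gives the assertion.

In case (ss) we use \cite[Theorem 1.2 and Proposition 4.7]{Pa1}. The representation $\bp$ is a direct sum of two $I$-stable subspaces, which are exchanged by $w_\lambda$. Each is a sum $M+M'$ of two $I$-stable subspaces which meet in an $I_1$-fixed line. The space $M$ is uniserial under the upper unipotent subgroup of $I$, and $M'$ under the lower one. Consider the action of $I_1$ from one layer of $M$ to the layer below. By equivariance under $T_0$, it is a non-zero multiple of $\beta$. For $M'$ it is a non-zero multiple of $\gamma$. Neither $\beta$ nor $\gamma$ vanishes on $H_\lambda$. So the $H_\lambda$-fixed vectors of $M+M'$ lie in the three-dimensional sum of the two lowest layers of $M$ and $M'$, and there they satisfy one non-trivial linear condition. They form a plane, on which $s$ has both eigenvalues. The assertion follows.

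By Nakayama's lemma, the dual of the $\theta$-eigenspace in $\Omega[p]^{H_\lambda}$ is therefore a quotient ring $\bar R$ of $R/p$. Let $b$ generate $I_1/H_\lambda$. The operator $\zeta=b+b^{-1}-2$ is $R$-linear and commutes with the four-group. So it is given by an element of $\bar R$, and $\zeta^p=0$.

By (B1), $\Omega[p]^{H_\lambda}$ is free over $\F[I_1/H_\lambda]$. Thus the kernel of $\zeta$ on this space fits into an exact sequence
\[
0\to\Omega[p]^{I_1}\to\ker\zeta\xrightarrow{\,b-b^{-1}\,}\Omega[p]^{I_1}\to0.
\]
The map $b-b^{-1}$ commutes with $w_\lambda$ and anticommutes with $s$. The space $\Omega[p]^{I_1}$ is the sum of its $\omega^{j}$- and $\omega^{-j}$-eigenspaces. These are exchanged by $w_\lambda$, and $s$ acts on both by $(-1)^j$. Hence the $\theta$-eigenspace in $\ker\zeta$ is dual to $R/\fa$. In other words, $\fa\bar R=\zeta\bar R$.

This has two consequences. First, $\fa^p\bar R=0$. Secondly, $\fa\bar R$ is principal, so $\bar R$ is killed by some $y\in\fa$ whose image in the two-dimensional space $\fa/(p,\fm\fa)$ is non-zero.

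As we vary $\theta$, the class of $\lambda$ and the injective hull, we obtain at most $16$ such elements $y_i$. Since $\F$ is large, there is an $x$ with $\fa=(p,x,y_i)$ for every $i$. Put $g_0=y_1^3\prod_iy_i$. By what we have shown and by \eqref{eq-K1}, the elements $x^p$ and $g_0$ kill $\Omega[p]^{H'}$ for each of the $p+1$ intermediate groups $H'$. So their squares kill $\Omega[p^2]^{H'}$.

In the group ring of $I_1/H$, the sum of the norm elements of the $p+1$ subgroups $H'/H$, minus the norm element of the whole group, equals $p$. Since $\Omega^H$ is divisible, we get $\Omega[p]^H\subset\sum_{H'}\Omega[p^2]^{H'}$. Every $A$ embeds in a sum of injective hulls, so the first assertion holds with $g=g_0^2$.

Finally, $\fa^{38}\subset(p,x,g)$. Filtering by the powers of $x^m$ gives
\[
\ell\big(\cQ/(p^m,x^{2pm},g^m)\cQ\big)\le2p\,\ell\big(\cQ/(p^m,x^m,g^m)\cQ\big)\le2p\,\ell(\cQ/\fa^{114m}\cQ).
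\]
By \eqref{eq-a}, for every $l\ge1$ we have
\[
\ell(\cQ/\fa^l\cQ)\le\sum_\sigma\ell\big(\cQ/(p^l,f_0^l,f_\sigma^l)\cQ\big)\le\sum_\sigma\ell(\cQ/\fa_\sigma^{3l}\cQ).\qedhere
\]
\end{proof}

\subsection{Reduction to the diagonal}
The next lemma is the source of the uniformity in $W$. Its proof is a quantitative form of the reduction to the diagonal in intersection theory.

\begin{lemma}\label{lem-diagonal}
Let $\sigma$ be a weight of $\bp$, and let $\cQ$ be a finitely generated $R$-module with $\ell(\cQ/\fa_\sigma\cQ)<\infty$. For all $m,n\ge1$,
\[
\mu_\sigma(n)\,\ell(\cQ/\fa_\sigma^m\cQ)\le49m^2\,\ell\big(\cQ\otimes_RY(L_n/p^m)\big).
\]
\end{lemma}

\begin{proof}
Write $R=\cO[[x_1,x_2,x_3]]$ with $\fa_\sigma=(p,x_2,x_3)$. Put $\bar\cQ=\cQ/\fa_\sigma^m\cQ$ and $Y=Y(L_n)$. The module $Y$ is finitely generated over $R$ and flat over $\cO$. On $P=\bar\cQ\otimes_\cO Y$ consider the commuting operators $\partial_i=x_i\otimes1-1\otimes x_i$. The quotient $P/(\partial_1,\partial_2,\partial_3)P$ is $\bar\cQ\otimes_RY$, which is a quotient of $\cQ\otimes_RY/p^m$. Therefore
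\begin{equation}\label{eq-diag}
\ell\big(P/(\partial_1^{7m},\partial_2^{7m},\partial_3^{7m})P\big)\le(7m)^3\,\ell(\cQ\otimes_RY/p^m).
\end{equation}

Let $Y'$ be the localization of $Y$ at $\fa_\sigma$, and let $P'$ be the image of $P$ in $\bar\cQ\otimes_\cO Y'$. Since $\sK_1$ acts trivially on $L_n/p$, equation \eqref{eq-K1} gives $\fa^3Y\subset pY$. By \eqref{eq-a} it follows that $\fa_\sigma^6Y'\subset pY'$. Hence $\partial_2^{7m}$ and $\partial_3^{7m}$ kill $P'$.

Through the second factor, $P'$ is a finitely generated $\cO[[x_1]]$-module without $x_1$-torsion. Its length after inverting $x_1$ is $e=\ell(\bar\cQ)\dim_{\F((x_1))}(Y'/p)$, and $e\ge\ell(\bar\cQ)\mu_\sigma(n)$. The operator $x_1\otimes1$ is nilpotent. So $\partial_1$ is injective on $P'$, and it has the same index as $1\otimes x_1$, which is $e$. Thus the left side of \eqref{eq-diag} is at least $\ell(P'/\partial_1^{7m}P')=7me$.
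\end{proof}

\section{The comparison of two levels}\label{sec-transfer}

We now prove \eqref{eq-transfer}. Since $\delta\ll1$, we may assume that $p\ge5$. We may also assume that $K$ is an integer.

For a regular block and a sign $\eta$, let $A$ be the summand of $\cS$ which lies in that block and on which $\cW=-\eta$. Let $\bp$, $\Omega$ and $\xi$ be attached to $\eta$ by Proposition \ref{prop-torus}. The linear forms $z\circ T_h$ are invariant under $t$, so they define elements of
\[
\cM_A=\Hom_G(A,\Omega)\cong\cK^\eta(A)^\vee.
\]
Let $\cQ_A$ be the quotient of $\cM_A$ by the $R$-submodule which they generate. Put
\[
h(m)=\sum_A\sum_\sigma\ell(\cQ_A/\fa_\sigma^m\cQ_A),
\]
where $A$ runs over the summands just defined and $\sigma$ over the weights of $\bp$.

\begin{prop}\label{prop-upper-level}
We have
\[
\sum_{2\le k\le K}Z(k,Np)\ll\psi(N)p^2K^2+\frac pK\,h(3600K).
\]
\end{prop}

\begin{prop}\label{prop-lower-level}
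For $W\ge10p$ and $m\ge1$ we have
\[
h(m)\ll\frac{p^2m^2}{W^2}\sum_{1\le n\le W-1}\ell(\cN_n(m)).
\]
\end{prop}

Proposition \ref{prop-lower-level}, Lemma \ref{lem-height} and \eqref{eq-defE} give
\[
h(m)\ll\psi(N)p^2m^3\Big(\frac{\cE(N,p,W)}m+\delta(N,W)+\frac1p\Big).
\]
Since $\psi(Np)\ge p^3\psi(N)$, Theorem \ref{thm-transfer} then follows from Proposition \ref{prop-upper-level}.

\subsection{The level $(Np)^3$}
We prove Proposition \ref{prop-upper-level}. Consider the span of the vectors $tu_f$, where $f$ runs over the newforms counted by $\sum_{k\le K}Z(k,Np)$. In each weight the corresponding symbols are cut out by rational linear conditions, so the span is defined over $E$. Let $\cU$ be its intersection with $\widehat\cS$. We have to bound the rank of $\cU$.

We have $z(\cU)=0$. By multiplicity one, $\cU$ is stable under every endomorphism of $\cS$ which commutes with $G$ and with the $T_h$. This applies to $\cW$, to the projections onto blocks, and to the centre of each block. The vectors of $\cU$ are fixed by $T_0$, and under $H$ they generate sums of representations $V_n$ with $n<K$. In particular,
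\begin{equation}\label{eq-Udeg}
D_1^K\cU=\bar D_2^K\cU=0.
\end{equation}

\subsubsection{The non-regular blocks}
Let $\cS'$ be the part of $\cS$ in the non-regular blocks. Its contribution to the rank is at most $\sum_{n<K}\dim\Hom_{\sK_0(p^3)}(L_n/p,\cS')$. The $\sK_0(p^3)$-module $L_n/p$ has $2n+1$ constituents, and they are characters. Induce one of them to $I$. Every character occurs $O(p)$ times in the result, because the torsion subgroup of $T_0$ acts freely on the non-trivial cosets in $I/\sK_0(p^3)$. After induction to $\sK$, every irreducible module therefore occurs $O(p)$ times. Only six irreducible modules map to $\cS'$, and by \eqref{eq-adm} each does so with multiplicity at most $p\psi(N)$. The contribution is $O(\psi(N)p^2K^2)$.

\subsubsection{The kernel of the map to $\cK$}
Let $\cU_A$ be the component of $\cU$ belonging to $A$. By \eqref{eq-uf}, the rule $u\mapsto p^{-K}u$ defines a map
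\begin{equation}\label{eq-UtoK}
\cU_A/p^K\to\cK^\eta(A).
\end{equation}
Its image lies in $\cQ_A^\vee$, because $\cU_A$ is stable under $R$ and the $T_h$ and is killed by $z$.

Regard $\cU_A/p^K$ as a submodule of $A$. An element of order $p$ in the kernel of \eqref{eq-UtoK} has the form $(t-1)v$. Since $t-1$ is injective, $v$ is killed by $p$ and fixed by $T_0$. By \eqref{eq-Udeg} and Lemma \ref{lem-degree}, the vector $tv$ is killed by $D_1^K$ and $\bar D_1^K$.

The graded ring of $\F[[\sK_1]]$ is a polynomial ring in the classes of $D_1$, $\bar D_1$ and $\sm{1+p}001-1$. So the left ideal generated by $D_1^K$, $\bar D_1^K$ and $T_0-1$ has codimension at most $[\sK:\sK_1T_0]K^2=p(p+1)K^2$ in $\F[[\sK]]$. By \eqref{eq-adm}, the kernels of the maps \eqref{eq-UtoK} have total length $O(\psi(N)p^2K^3)$.

\subsubsection{The image}
Let $\fn$ be the maximal ideal of $\cO[[H]]$, and let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\mathfrak{sl}_2$. For $u\in\cU$ put
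\[
B=\sum_{i<2K,\ j<K}\cO\,\mathsf e^i\mathsf f^ju.
\]
This lattice is stable under $\mathsf e$, $\mathsf f$ and $\mathsf h$. The group $H$ is topologically generated by $\exp(p\mathsf e)$, $\exp(p^2\mathsf f)$ and $\exp(p\mathsf h)$. Hence $\fn B\subset pB$.

On $B[1/p]$ we have $D_1^{2K}=\bar D_2^{2K}=0$ and
\[
\mathsf e=p^{-1}\log(1+D_1),\qquad\mathsf f=p^{-2}\log(1+\bar D_2).
\]
The coefficient of $D^l$ in any power of $\log(1+D)$ lies in $p^{-l}\Z_p$. So $B\subset p^{-8K}\widehat\cS$, and therefore $\fn^{9K}u\subset p^K\widehat\cS$. This shows that $\cU_A/p^K\subset A[\fn^{9K}]$.

The elements $x^{2p}$ and $g$ of Proposition \ref{prop-ann} commute with $H$ and kill $A[\fn]=A[p]^H$. So they map $A[\fn^i]$ into $A[\fn^{i-1}]$. With $m=9K$, the image of \eqref{eq-UtoK} is thus killed by $p^m$, $x^{2pm}$ and $g^m$. By Proposition \ref{prop-ann}, the images have total length at most $2p\,h(3600K)$. Adding the lengths of the kernels and the images, and dividing by $K$, we obtain Proposition \ref{prop-upper-level}.

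\subsection{The level $N^3$}
We prove Proposition \ref{prop-lower-level}. We first check that $\Hom_\sK(\cdot,A)$ is exact on finite modules. It suffices to extend homomorphisms from $L'$ to $L$ when $\sigma=L/L'$ is irreducible. If $\dim\sigma>1$, the obstruction lies in $H^2_c(\Gamma_0(N^3),\sigma^\vee)$, since modular symbols compute $H^1_c$ when $p\ge5$ \cite{AS}. This group is the module of coinvariants of $\sigma^\vee$, which is zero. If $\dim\sigma=1$, then $\mathrm{Ext}^1_\sK(\sigma,A)=0$. Indeed, $A$ has a resolution by sums of $\Omega$ and $\Omega'$, which are injective for $\sK$ and do not contain $\sigma$.

Call $n$ \emph{suitable} for $A$ if $(-1)^n=\eta$ and, in case (ps), $n\not\equiv-j\pmod{p-1}$. For suitable $n$, consider the map
\begin{equation}\label{eq-compare}
\cM_A\otimes_RY(L_n/p^m)\to\Hom_\sK(L_n/p^m,A)^\vee
\end{equation}
of \eqref{eq-eval}. By exactness, the target has length $m\sum_\sigma\mu_\sigma(n)d_\sigma$. By \eqref{eq-mult}, the length of the source is at most the same number.

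Fix an embedding $\cO/p^m\subset E/\cO$. Since $wv_n=\eta v_n$, the rule $\phi\mapsto\xi(\phi(v_n))$ defines an element $y_0\in Y(L_n/p^m)$. The map \eqref{eq-compare} sends $(z\circ T_h)\otimes y_0$ to the linear form $\phi\mapsto z(T_h\phi(v_n))$. Let $\cN_{A,n}$ be the common kernel of these forms in $\Hom_\sK(L_n/p^m,A)$. They span a submodule of colength $\ell(\cN_{A,n})$ in the target. Hence the elements $(z\circ T_h)\otimes y_0$ span a submodule of colength at most $\ell(\cN_{A,n})$ in the source. It follows that
\[
\ell\big(\cQ_A\otimes_RY(L_n/p^m)\big)\le\ell(\cN_{A,n}).
\]
For each weight $\sigma$ of $\bp$, Lemma \ref{lem-diagonal} now gives
\begin{equation}\label{eq-onen}
\mu_\sigma(n)\,\ell(\cQ_A/\fa_\sigma^m\cQ_A)\le49m^2\,\ell(\cN_{A,n}).
\end{equation}

Write $\sigma=\sigma_{j_1}$. Since $W\ge10p$, there are $\gg W/p$ integers $i$ with
\[
1\le i\le W/(p+1),\qquad(-1)^{i-j_1}=\eta,\qquad i\not\equiv0\pmod{p-1}.
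\]
For each of them there are $\gg W/p$ integers $n\in[W/2,W-1]$ with $n\equiv i-j_1\pmod{p-1}$. Such an $n$ is suitable, and $\sigma$ occurs in the piece $i$ of $L_n/p$. So the sum of $\mu_\sigma(n)$ over the suitable $n\le W-1$ is $\gg W^2/p^2$.

Sum \eqref{eq-onen} over these $n$, and then over $\sigma$ and $A$. For fixed $n$, the modules $\cN_{A,n}$ form a direct sum inside $\cN_n(m)$. This proves Proposition \ref{prop-lower-level}.

\section{Small prime factors}\label{sec-small}

In this section the implied constants may depend on everything except $K$.

\begin{prop}\label{prop-fixed}
For every square-free $N$ we have $\delta(N,K)\ll_N1/K$.
\end{prop}

The case $N=1$ is Proposition \ref{prop-levelone}. We assume the bound for $N$ and prove it for $Np$, where $p\nmid N$ is any prime, possibly $2$ or $3$.

Let $A$ be the component of $\cS$ in one block, which need not be regular. Let $\Pi$ be the corresponding summand of the admissible Banach representation $\widehat\cS[1/p]$. Let $\TT\subset\End_G(A)[1/p]$ be the algebra generated by $R[1/p]$, $\cW$ and the $T_h$. It is commutative and finite over $R[1/p]$, hence noetherian.

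\subsection{Algebraic vectors}
Call an admissible Banach representation of $\sK$ \emph{small} if its dual is a torsion module over the Iwasawa algebra of a uniform open subgroup. Recall that admissible Banach representations form an abelian category, in which images are closed and the rank of the dual is additive.

\begin{lemma}\label{lem-count}
If $B$ is small, then $\sum_{n\le K}\dim\Hom_{\sK'}(V_n,B)\ll K$ for every open subgroup $\sK'$. If $B$ is not small, then for each sign $\eta$ and all large $K$,
\[
\sum_{n\le K,\ (-1)^n=\eta}\dim\Hom_\sK(V_n,B)\gg K^2.
\]
\end{lemma}

\begin{proof}
Suppose that $B$ is small, with invariant unit ball $B^0$. We may take $\sK'$ to be a uniform principal congruence subgroup. Let $g_1,g_2,g_3$ be its upper unipotent, lower unipotent and diagonal generators, and let $\fn$ be the maximal ideal of $\F[[\sK']]$. Intersect the sum of all copies of $V_n$, for $n\le K$, with $B^0$. The reduction of this lattice is killed by each $(g_i-1)^{2K+1}$, and so by $\fn^{6K+3}$. The dual of $B^0/p$ has dimension at most two over $\F[[\sK']]$. Hence
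\[
\sum_{n\le K}(2n+1)\dim\Hom_{\sK'}(V_n,B)\ll K^2,
\]
and a dyadic summation gives the first bound.

Suppose that $B$ is not small, and put $\Lambda=\cO[[\sK]][1/p]$. The images of all homomorphisms $B^*\to\Lambda$ generate a non-zero two-sided ideal. The group $\sK$ has no non-trivial finite normal subgroup. So $\F[[\sK]]$ is a prime ring \cite{AB}, and hence so is $\Lambda$. By Goldie's theorem the ideal contains a regular element. Thus for some $l$ there is a map $(B^*)^l\to\Lambda$ with torsion cokernel. Dually, there is a map $C(\sK,E)\to B^l$ with small kernel. Since $V_n$ occurs $2n+1$ times in $C(\sK,E)$, the second bound follows from the first.
\end{proof}

\subsection{Invariant linear forms}
Put $M=A^\vee$ and $\cH=(M^{t=1})_{T_0}[1/p]$. This is a $\TT$-module with an involution $w$, and $z$ defines an element of it. Evaluation at a vector of $\Pi^{T_0}$ is a linear form on $\cH$.

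\begin{lemma}\label{lem-H}
{\rm(i)} The module $\cH$ is finitely generated over $\TT$.

{\rm(ii)} If $x\subset\TT$ is the maximal ideal of a newform of level $(Np)^3$, then $\cH/x\cH$ has dimension at most two over $\TT/x$.

{\rm(iii)} Let $\phi:V_n\to\Pi$ be a non-zero cuspidal new symbol of level $N^3$ or $(Np)^3$. Then evaluation at $u=\phi(v_n)$ is non-zero on $\cH$.
\end{lemma}

\begin{proof}
Let $\gamma=\sm{1+2p}001$.

(i) It suffices to prove that, for each admissible $A'$ in the block, the Koszul homology of $(t-1,\gamma-1)$ on $A'^\vee$ is finitely generated over $R$. For irreducible $A'$ this homology is finite. This follows from the descriptions of principal series and of supersingular representations in the proof of Proposition \ref{prop-torus}, which hold for every $p$. So it is finite whenever $\fm A'=0$, since $A'$ then has finite length.

In general, fix generators of $\fm$ and use induction on the number of them which act non-trivially. If $a$ is one of these, the assertion holds for $A'[a]$ and $A'/aA'$. By the long exact sequences, the homology for $A'$ is finitely generated modulo $a$. It is compact, so the topological Nakayama lemma applies.

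(ii) The ideal $x$ determines a point of $R[1/p]$, and hence a two-dimensional semisimple representation $V$ of the Galois group of $\Q_p$. We use the following alternative, valid for all $p$ after a finite extension of scalars (\cite[\S1.1]{Pa2}, \cite[\S6]{PT}). If $V$ is reducible, the irreducible constituents of $\Pi[x]$ are subquotients of unitary principal series. If $V$ is irreducible, $\Pi[x]$ is a sum of copies of Colmez's representation $\Pi(V)$.

The locally algebraic vectors generated by our newform have supercuspidal smooth part, which excludes the first case. By multiplicity one, $\Pi[x]=\Pi(V)$. By \cite{Co} and \cite{CDP}, the restriction of $\Pi(V)^*$ to the Borel subgroup is the space of bounded sequences in $\varprojlim_\psi D^\natural(V')$, where $V'$ is a twist of $V$. Its $t$-invariants are $H^1_{\mathrm{Iw}}(\Q_p,V')$. The $T_0$-coinvariants of this module embed in $H^1(\Q_p,V')$, which has dimension two.

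It remains to identify these coinvariants with $\cH/x\cH$. For admissible $A'$, the cokernel of $t-1$ on $A'^\vee$ is dual to a module of $SL_2(\Q_p)$-fixed vectors, by Lemma \ref{lem-degree}. After inverting $p$, it is therefore supported at reducible points. So the functor $A'\mapsto((A'^\vee)^{t=1})_{T_0}$ becomes right exact after localization at $V$. In particular it commutes with passage to the quotient by $x$.

(iii) Scale $u$ to lie in $\widehat\cS$, and suppose that it kills $M^{t=1}$. For every $m$, the image of $p^{-m}u$ in $A$ is then $(t-1)y_m$ for some $y_m\in A$. The vector $(\gamma-1)y_m$ is fixed by $t$, so it is fixed by $SL_2(\Q_p)$, and hence by $\gamma^2$. By Lemma \ref{lem-degree}, all the vectors $ty_m$ are killed by the left ideal
\[
J=\big(D_3^{n+1},\ \bar D_3^{n+1},\ (\gamma^2-1)(\gamma-1)\big)\subset\cO[[\sK]].
\]
The quotient $\cO[[\sK]]/J$ is finitely generated over $\cO$, as one sees in the graded ring of a uniform subgroup. So $A[J]$ is cofinitely generated. Passing to Tate modules, we get $u\in(1-t^{-1})\Pi[J]$. Each vector of $\Pi[J]$ generates a finite-dimensional representation of $\sK$, and so it is locally algebraic.

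Thus every $t$-invariant linear form on the locally algebraic vectors kills $u$. This is impossible. Indeed, project onto the summand $\pi_{f,p}\otimes V_n$ of a newform $f$ which occurs in $\phi$. On $\pi_{f,p}$ take the local zeta integral, divided by the local $L$-factor, at the point $1/2$. On $V_n$ take the coefficient of $v_n$. The resulting form is $t$-invariant, and it is non-zero at $u$ because the first factor of $u$ is the newvector.
\end{proof}

\subsection{Proof of Proposition \ref{prop-fixed}}
Fix a sign $\eta$. Consider the newforms $f$ of level $(Np)^3$ with $\epsilon(f)=1$ and $L(1/2,f)=0$, for which $u_f$ belongs to our block and $\cW u_f=-\eta u_f$. Let $\Sigma$ be the set of their maximal ideals in $\TT$. For $\Sigma'\subset\Sigma$, let $B(\Sigma')$ be the closure of $\sum_{x\in\Sigma'}\Pi[x]$. By Lemma \ref{lem-count} it suffices to show that $B(\Sigma)$ is small.

Suppose that it is not. Among the subsets $\Sigma'$ for which $B=B(\Sigma')$ is not small, choose one whose Zariski closure is minimal. This closure is irreducible, so it is defined by a prime ideal $\mathfrak p$, and $\mathfrak pB=0$.

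Let $a\in\TT\smallsetminus\mathfrak p$. Then $B/aB$ is a quotient of $B(\{x\in\Sigma':a\in x\})$, which is small by minimality. So $B[a]$ is small too. By Lemma \ref{lem-count}, for each sign $\eta'$ and all large $K$ we have
\begin{equation}\label{eq-many}
\sum_{n\le K,\ (-1)^n=\eta'}\dim\{\phi\in a\Hom_\sK(V_n,B):\phi\text{ is cuspidal}\}\gg K^2.
\end{equation}

Let $\bar\cH^{\pm}$ be the eigenspaces of $w$ on $\cH/\mathfrak p\cH$. If $\bar\cH^{\eta'}$ were killed by some $a\notin\mathfrak p$, the symbols in \eqref{eq-many} would contradict Lemma \ref{lem-H}(iii). So both eigenspaces have positive rank over $\TT/\mathfrak p$. By Lemma \ref{lem-H}(i) and (ii), both have rank one.

Hence $\bar\cH^\eta$ is free of rank one over a dense open subset of $\operatorname{Spec}\TT/\mathfrak p$. Let $x\in\Sigma'$ lie in this subset, and let $f$ be a corresponding newform. By \eqref{eq-uf} and Lemma \ref{lem-H}(iii), evaluation at $u_f$ is non-zero on the line $\bar\cH^\eta/x\bar\cH^\eta$. Since $z(u_f)=0$, the image of $z$ in this line is zero. These points $x$ are dense, so some $a\notin\mathfrak p$ kills the image of $z$ in $\bar\cH^\eta$.

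Take this $a$, and take $\eta'=\eta$. Every symbol $\phi$ in \eqref{eq-many} satisfies $\cW\phi=(-1)^{n+1}\phi$ and $z(T_h\phi(v_n))=0$ for all $h$ prime to $Np$. So it is a combination of the symbols $\phi_f$ of the newforms counted by $Z(n+1,N)$. This contradicts the bound $\delta(N,K)\ll1/K$, and Proposition \ref{prop-fixed} follows.

\section{Non-vanishing of modular $L$-values}\label{sec-final}

\begin{prop}\label{prop-average}
If $X\to\infty$ and $K/\log X\to\infty$, then $\sum^\flat_{N\le X}\delta(N,K)=o(X)$.
\end{prop}

\subsection{The order of the prime factors}
We prove Proposition \ref{prop-average}. Fix $\varepsilon>0$, and let $y$ be a large constant depending on $\varepsilon$. Let $P$ be the largest prime factor of $N$, and write
\[
N=N_0\,p_1\cdots p_r\,P,\qquad y<p_1<\dots<p_r<P,
\]
where the prime factors of $N_0$ are at most $y$. We shall start at the level $N_0^3$, insert $p_r,\dots,p_1$ in decreasing order, and insert $P$ last.

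Let $C$ be as in Theorem \ref{thm-transfer}, and put $L=(\log X)^{2\log C+3}$. Call $N\le X$ \emph{typical} if the following conditions hold.
\begin{itemize}
\item[(a)] $P>X^\varepsilon$.
\item[(b)] $r\le2\log\log X$.
\item[(c)] Every prime factor of $N/P$ is at most $PL^{-r}$.
\item[(d)] $\sum_{i\le r}C^i/p_i\le\varepsilon$.
\end{itemize}
For large $X$, all but $O(\varepsilon X)$ of the square-free $N\le X$ are typical. For (a) and (b) this is classical. If (a) and (b) hold and (c) fails, then $N$ has a prime factor $p$ with $PL^{-2\log\log X}<p<P$. By Mertens' theorem, the number of such $N$ is $O_\varepsilon(X(\log\log X)^2/\log X)$. For (d), we have
\[
\sideset{}{^\flat}\sum_{N\le X}\sum_{i\le r}\frac{C^i}{p_i}
\le\sum_{p>y}\frac Cp\cdot\frac Xp\prod_{q<p}\Big(1+\frac{C-1}q\Big)
\ll X\sum_{p>y}\frac{(\log p)^C}{p^2}.
\]
We choose $y$ so large that the left side is at most $\varepsilon^2X$.

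Let $N$ be typical. Define $a$ by $2^{a-1}<P\le2^a$, and put
\[
W_i=10\cdot2^aL^{-i},\qquad M_i=N_0\,p_{i+1}\cdots p_r\qquad(0\le i\le r).
\]
By (c) we have $W_i\ge10p_i$, and by (a) and (b) we have $W_r\ge L$ for large $X$. By \eqref{eq-budget}, $\cE(M_i,p_i,W_i)\ll W_i\log X$. So Theorem \ref{thm-transfer} gives
\[
\delta(M_{i-1},W_{i-1})\le C\,\delta(M_i,W_i)+\frac C{p_i}+O\Big(\frac{\log X}L\Big)\qquad(1\le i\le r).
\]
Only finitely many values of $M_r=N_0$ occur. Hence $\delta(M_r,W_r)\ll_y1/L$ by Proposition \ref{prop-fixed}. Using (b) and (d), we obtain
\[
\delta(N/P,W_0)\le\varepsilon+O_y\Big(\frac{C^r\log X}L\Big)=\varepsilon+o(1).
\]
One more application of Theorem \ref{thm-transfer} gives
\begin{equation}\label{eq-last}
\delta(N,K)\ll\varepsilon+o(1)+\frac{\cE(N/P,P,10\cdot2^a)}K .
\end{equation}

We average the last term over $P$. For fixed $M=N/P$ and $a$, inequality \eqref{eq-budget} gives
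\[
\sum_{2^{a-1}<P\le2^a,\ P\nmid M}\cE(M,P,10\cdot2^a)\ll\frac{2^a\log X}a\ll\frac{2^a}\varepsilon .
\]
The sum of this over $2^a\le2X/M$ and $M\le X$ is $O(\varepsilon^{-1}X\log X)$. Using \eqref{eq-last} for typical $N$, and $\delta\ll1$ for the others, we conclude that
\[
\frac1X\sideset{}{^\flat}\sum_{N\le X}\delta(N,K)\ll\varepsilon+o(1)+\frac{\log X}{\varepsilon K}.
\]
Since $\varepsilon$ is arbitrary, Proposition \ref{prop-average} follows.

\subsection{Proof of Theorem \ref{thm-main}}
We have $\delta\ll1$ and $\sum^\flat_{N\le X}\psi(N)^2\ll X^7$. So Cauchy's inequality and Proposition \ref{prop-average} give
\begin{equation}\label{eq-total}
\sideset{}{^\flat}\sum_{N\le X}\sum_{2\le k\le K}Z(k,N)=o(X^4K^2).
\end{equation}
For $N>1$, the number of $\pi\in\cA(2k,N^3)$ with a given root number is
\[
\frac{2k-1}{24}\,\psi(N)\frac{\varphi(N)^2}{N^2}+O(N^2)
\]
by \cite{PQ}. The first assertion follows. This number is at least $cKX^3$ outside a set of pairs $(N,k)$ whose upper density tends to zero with $c$. So \eqref{eq-total} gives the second assertion as well.

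\subsection{Proof of Theorem \ref{thm-harmonic}}
Put $\omega_\pi=\Lf(1,\pi,\mathrm{sym}^2)^{-1}$, so that $\omega_\pi\ll_\epsilon X^\epsilon$. We may assume that $N\ge X^{1/2}$. Let $\lambda_\pi$ denote the normalized Hecke eigenvalues, and put
\[
S(\pi)=\sum_{q\le X^{1/20},\ q\nmid N}\frac{\lambda_\pi(q^2)}q,
\]
the sum being over primes. Apply the two formulas of \cite[Theorem 1.1]{PWZ}, estimating the Kloosterman sums trivially. For sums over $\cA(2k,N^3)$ they give
\begin{equation}\label{eq-petersson}
\sum\omega_\pi\asymp kN^2\varphi(N),\quad
\sum\epsilon(\pi)\omega_\pi=o\Big(\sum\omega_\pi\Big),\quad
\sum\omega_\pi S(\pi)^2\ll\sum\omega_\pi .
\end{equation}

A form in $\cA(2k,N^3)$ with complex multiplication comes from a field whose discriminant is divisible by every odd prime factor of $N$. Counting Hecke characters, we find $O(N^{5/2+\epsilon})$ such forms, and their total weight is negligible. The symmetric squares of the other forms are cuspidal, and each arises from $O(X^\epsilon)$ forms. By the density theorem of \cite{HT}, there is $c>0$ such that all but $O(X)$ of their $L$-functions have no zero with $\Re s>1-c$ and $|\Im s|\le X$. For these, the usual contour shift gives $\log\omega_\pi=-S(\pi)+O(1)$.

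By \eqref{eq-petersson}, for any large fixed $T$ the forms with $\omega_\pi>T$ have total weight $O(X^4K^2/\log^2T)$. By \eqref{eq-total}, the remaining forms with $\epsilon(\pi)=1$ and $\Lf(1/2,\pi)=0$ have total weight $o(X^4K^2)$. Letting $T\to\infty$, we see that \eqref{eq-total} also holds with the weights $\omega_\pi$. Together with \eqref{eq-petersson}, this proves the theorem.

\appendix
\section{Level one}\label{app}

The following result is due to Jin \cite{Jin}. We include a short proof. Its last step is \cite[Lemma 2.1]{Xue}.

\begin{prop}\label{prop-levelone}
We have $Z(k,1)=0$ for every $k$.
\end{prop}

\begin{proof}
Let $f$ be an eigenform of level one and weight $2k$ with $k$ even. Let $\sum c(n)q^n$ be the corresponding eigenform in Kohnen's plus space of weight $k+1/2$. For a fundamental discriminant $D>0$, we have $c(D)=0$ if and only if $L(1/2,f\otimes\chi_D)=0$ \cite{KZ}. By \cite{FH}, $c(D)\ne0$ for some $D\equiv1\pmod8$.

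Suppose that $L(1/2,f)=0$. Then $c(1)=0$, and the Hecke relations give $c(m^2)=0$ for all $m$. Divide by $c(D)$, take the trace to $\Q$, and keep only the terms with $n\equiv1\pmod8$. After scaling we get a form $F$ of weight $k+1/2$ on some $\Gamma_0(2^a)$. Its coefficients are coprime integers, and they vanish at all squares.

Let $\theta=\sum_{m\in\Z}q^{m^2}$, so that $\theta\equiv1\pmod2$. The form $\theta^3F$ has even integral weight and trivial character. So it is a $2$-adic modular form of level one \cite[Th\'eor\`eme 5.4]{Se}. Hence $\bar F=F\bmod2$ is a non-zero polynomial in $\bar\Delta=\sum_{m>0\text{ odd}}q^{m^2}$, and it involves only odd powers of $\bar\Delta$.

By Nicolas and Serre \cite[Th\'eor\`eme 5.1]{NS}, we have $T_3^iT_5^j\bar F=\bar\Delta$ for some $i,j\ge0$. Comparing exponents modulo $8$ gives $3^i5^j\equiv1$, so $i$ and $j$ are even. Then $T_3^iT_5^j$ is a linear combination of operators $T_{m^2}$. Taking first coefficients, we find that $\bar F$ has a non-zero coefficient at a square, which is a contradiction.
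\end{proof}

\end{document}
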